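\documentclass[a4paper,10pt]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\argument}{\mathord{\,\cdot\,}}
\newcommand{\dx}{\;\mathrm{d}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\modulus}[1]{\left\lvert #1 \right\rvert}
\newcommand{\inner}[2]{\left(#1 \mid #2\right)}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{remarks}[definition]{Remarks}
\newtheorem{example}[definition]{Example}
\newtheorem{examples}[definition]{Examples}
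\newtheorem{open_problem}[definition]{Open Problem}
\newtheorem*{problem}{Problem}

\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Positive semigroups on von Neumann algebras]{Positive semigroups on von Neumann algebras -- automatic norm continuity and sharp constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $C_0$-semigroup on a von Neumann algebra is known to have a bounded generator if the algebra is commutative or the semigroup is completely positive. We settle the case of positive semigroups on arbitrary von Neumann algebras. More precisely, the following four results hold on every von Neumann algebra and, more generally, on every unital $C^*$-algebra with the Grothendieck property:

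(i) If linear operators $T_n$ converge strongly to the identity and $c := \limsup \norm{T_n} \le 2$, then $\limsup \norm{T_n - \id} \le 4 - 4/c^2$. The bound is optimal for each $c$. In particular, positive operators that converge strongly to the identity do so in operator norm.

(ii) Every $C_0$-semigroup with $\limsup_{t \downarrow 0} \norm{T(t)} < 2/\sqrt{3}$, and hence every positive one, has a bounded generator. The constant is optimal.

(iii) Every densely defined dissipative operator is bounded.

(iv) There is no proper dense Banach subalgebra. Consequently, every closable densely defined derivation is bounded.

The proofs are based on an idea from the theory of ordered Banach spaces: disjoint sequences are replaced by order bounded positive series, which are summed by taking suprema.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

\subsection*{Strong versus uniform continuity}

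Dynamical semigroups on von Neumann algebras are usually required to be weak* continuous in time. One reason for this convention is that norm continuity of all orbits tends to force the generator to be bounded. For groups of ${}^*$-automorphisms this goes back to Kallman \cite{Kallman1969, Kallman1970}; see also \cite{Elliott1972}.

Beyond automorphisms there are two lines of results. The first one restricts the algebra. Kishimoto and Robinson \cite{KishimotoRobinson1981} proved in 1981 that every positive $C_0$-semigroup on $L^\infty$ has a bounded generator. Lotz \cite{Lotz1985} showed the same for all $C_0$-semigroups on Grothendieck spaces with the Dunford--Pettis property; see also \cite{Coulhon1984} and, for later developments, \cite[Section~6.4]{GonzalezKania2021} and \cite{AraujoBarbosaSeoane2026}. All von Neumann algebras are Grothendieck spaces by a theorem of Pfitzner \cite{Pfitzner1994}. However, they have the Dunford--Pettis property only if they are finite direct sums of matrix algebras over commutative algebras \cite{ChuIochum1990}, and the conclusion of Lotz's theorem is false on $\calL(\ell^2)$.

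The second line restricts the operators. Completely positive semigroups on properly infinite algebras were treated by Groh, see \cite[Part~D]{Nagel1986}. Elliott \cite{Elliott2000} proved, for every von Neumann algebra, that a sequence of completely positive maps which converges strongly to the identity converges in operator norm.

The case that lies between the theorems of Kishimoto--Robinson and Elliott has, to the best of our knowledge, remained open.

\begin{problem}
Let $A$ be a von Neumann algebra. Does every positive $C_0$-semigroup on $A$ have a bounded generator? More generally, if a sequence of positive operators on $A$ converges strongly to the identity, does it converge in operator norm?
\end{problem}

\subsection*{Contributions}

We answer both questions affirmatively. Positivity turns out to matter only through its effect on the operator norm, and we determine exactly how large this norm may be.

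First, we prove an optimal estimate for $\limsup \norm{T_n - \id}$ in terms of $\limsup \norm{T_n}$ for arbitrary operators $T_n$ that converge strongly to $\id$ (Theorem~\ref{thm:sequences} and Example~\ref{exa:schur}). It answers the second question and contains Elliott's theorem (Corollary~\ref{cor:positive}).

Second, we deduce that a $C_0$-semigroup with $\limsup_{t \downarrow 0}\norm{T(t)} < 2/\sqrt{3}$ has a bounded generator (Corollary~\ref{cor:semigroups}). This answers the first question. The constant cannot be improved (Example~\ref{exas:semigroups}\ref{exas:semigroups:itm:sharp}).

Third, we show that no semigroup is needed: a densely defined dissipative operator is bounded, without any range condition (Theorem~\ref{thm:dissipative}).

Fourth, we prove a theorem on dense subalgebras (Theorem~\ref{thm:subalgebras}). It implies that every closable densely defined derivation is bounded, whether or not it generates a group (Corollary~\ref{cor:subalgebras}).

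Our starting point is Gl\"uck's result \cite[Theorem~3.1]{Glueck2024} on separable ordered Banach spaces with normal cone: if all order bounded increasing sequences have a supremum, then they all converge in norm. His idea is to give up the disjoint sequences of the classical lattice proof. He works instead with positive vectors whose partial sums are merely order bounded, sums all subseries by taking suprema, and shows that the resulting family of vectors is too large for a separable space.

In Section~\ref{sec:series} we apply this construction with separability replaced by a pointwise null sequence of seminorms. The fact that no disjointness is needed is used in Section~\ref{sec:control}: order bounded series are easy to construct in a non-commutative $C^*$-algebra, and this lets us control the seminorms by a single positive functional. Sections~\ref{sec:sequences}--\ref{sec:subalgebras} contain the four results above. The sharp constants come from a lemma about Hilbert space contractions, which is proved in Appendix~\ref{app:completion}.

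\subsection*{Notation and terminology}

For a Banach space $X$ we write $B_X$ for its closed unit ball, $X'$ for its dual and $\calL(X)$ for the bounded linear operators on $X$. \emph{Strong convergence} $T_n \to T$ in $\calL(X)$ means $\norm{T_n x - Tx} \to 0$ for all $x \in X$. Likewise, the notions \emph{$C_0$-semigroup}, \emph{dense} and \emph{closable} always refer to the norm of $X$, even if $X$ is a von Neumann algebra. We call $X$ a \emph{Grothendieck space} if every weak* null sequence in $X'$ is weakly null.

A \emph{null sequence of seminorms} on $X$ is a sequence $(p_n)$ of continuous seminorms such that $p_n(x) \to 0$ for each $x \in X$. By the uniform boundedness principle there is then a number $L$ with $p_n \le L \norm{\argument}$ for all $n$. We extend every continuous seminorm $p$ on $X$ to the bidual by
\begin{equation}
\label{eq:extension}
	p(x) := \sup\{\modulus{\varphi(x)} : \varphi \in X', \ \modulus{\varphi(\argument)} \le p \text{ on } X\} \qquad (x \in X'').
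\end{equation}
This is a weak* lower semicontinuous seminorm, and it agrees with $p$ on $X$ by the Hahn--Banach theorem.

An \emph{ordered Banach space} is a real Banach space $X$ ordered by a closed cone $X_+$. The cone is \emph{normal} if there is a number $C$ such that $0 \le x \le y$ implies $\norm{x} \le C\norm{y}$.

All $C^*$-algebras $A$ under consideration are complex, non-zero and unital. The self-adjoint part $A_\sa$ is an ordered Banach space with normal cone $A_+$, and we put $B_A^+ := B_A \cap A_+$. The set of positive functionals is denoted by $A'_+$. An operator $T \in \calL(A)$ is \emph{positive} if $TA_+ \subseteq A_+$; in this case $\norm{T} = \norm{T1}$ by the Russo--Dye theorem \cite[Corollary~2.9]{Paulsen2002}.

We regard $A''$ as a von Neumann algebra, on which the elements of $A'$ act as normal functionals. Kaplansky's density theorem says that $B_A$ is $\sigma$-strong* dense in $B_{A''}$. Let $(\pi_i, H_i)_{i \in I}$ contain one irreducible representation of $A$ from each equivalence class. Then $\norm{x} = \sup_i \norm{\pi_i(x)}$ for $x \in A$. Moreover, there are pairwise orthogonal central projections $e_i \in A''$ and normal ${}^*$-isomorphisms $e_iA'' \cong \calL(H_i)$ under which $e_i x$ corresponds to $\pi_i(x)$. We refer to \cite{Pedersen1979, Takesaki1979} for these facts.

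Inner products are linear in the second argument, and $\theta_{\eta,\xi}$ denotes the operator $h \mapsto \inner{\xi}{h}\eta$.

\section{Order bounded series and sequences of seminorms}
\label{sec:series}

Infinite-dimensional von Neumann algebras are never separable, so \cite[Theorem~3.1]{Glueck2024} does not apply to them. The following extension does.

\begin{theorem}
\label{thm:series}
Let $X$ be an ordered Banach space with normal cone that satisfies at least one of the following conditions:
\begin{enumerate}[label=\upshape(\arabic*)]
	\item Every order bounded increasing sequence in $X$ has a supremum.
	\item $X$ is a Grothendieck space.
\end{enumerate}
Let $(z_k)$ be a sequence in $X_+$ and let $v \in X_+$ satisfy $z_1 + \dots + z_m \le v$ for all $m$. Then every null sequence of seminorms $(p_n)$ on $X$ satisfies $\sup_{k} p_n(z_k) \to 0$ as $n \to \infty$.
\end{theorem}

We use Phillips' lemma \cite[Chapter~VII]{Diestel1984}: if $\nu_n : 2^\bbN \to \bbR$ are bounded and finitely additive and $\nu_n(E) \to 0$ for each $E \subseteq \bbN$, then $\sum_k \modulus{\nu_n(\{k\})} \to 0$.

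\begin{proof}[Proof of Theorem~\ref{thm:series}]
\emph{Step~1:} We sum all subseries.

Assume (1). As in the proof of \cite[Theorem~3.1]{Glueck2024}, we define $\mu(E) \in X$ for $E \subseteq \bbN$ to be the supremum of the increasing sequence $\big(\sum_{k \in E,\, k \le m} z_k\big)_m$. The supremum of the sum of two increasing sequences is the sum of their suprema, so $\mu$ is finitely additive. It is norm bounded because $0 \le \mu(E) \le v$ and the cone is normal.

Assume (2). By normality the sums $\sum_{k \in F} z_k$ over finite sets $F$ are uniformly bounded. So there is a number $M$ with $\sum_k \modulus{\varphi(z_k)} \le M\norm{\varphi}$ for all $\varphi \in X'$. We define $\mu(E) \in X''$ to be the weak* sum of $(z_k)_{k \in E}$. Again, $\mu$ is bounded and finitely additive.

In both cases $\mu(\{k\}) = z_k$, and $\varphi_n(\mu(E)) \to 0$ for each $E \subseteq \bbN$ and each weak* null sequence $(\varphi_n)$ in $X'$.
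\smallskip

\emph{Step~2:} We test against the seminorms.

By the Hahn--Banach theorem there are indices $k_n$ and functionals $\varphi_n \in X'$ such that $\modulus{\varphi_n(\argument)} \le p_n$ and $\varphi_n(z_{k_n}) \ge \frac12 \sup_k p_n(z_k)$. The sequence $(\varphi_n)$ is weak* null. So Phillips' lemma applies to $\nu_n := \varphi_n \circ \mu$ and gives $\varphi_n(z_{k_n}) \to 0$.
\end{proof}

\begin{remark}
To recover Gl\"uck's theorem, let $X$ be separable and let $p_n$ be the distance to the span of the first $n$ terms of a dense sequence. Theorem~\ref{thm:series} shows that the weakly null sequence $(z_k)$ is relatively compact, hence norm null. If $(x_m)$ is increasing and order bounded, this applies to the increments of each subsequence of $(x_m)$. So $(x_m)$ is a Cauchy sequence.
\end{remark}

\begin{definition}
A unital $C^*$-algebra $A$ satisfies \emph{condition}~(G) if $A_\sa$ satisfies (1) or (2) in Theorem~\ref{thm:series}.
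\end{definition}

\begin{examples}
\leavevmode
\begin{enumerate}[label=(\alph*)]
	\item Every von Neumann algebra satisfies (G) by virtue of (1), and so does every unital monotone $\sigma$-complete $C^*$-algebra.

	\item If $A$ is a Grothendieck space, then so is $A_\sa$, as one sees by extending real functionals to hermitian ones. Hence $A$ satisfies (G). Von Neumann algebras are Grothendieck spaces \cite{Pfitzner1994} and this property passes to quotients. So (G) holds for the Calkin algebra and for norm ultraproducts of von Neumann algebras.
\end{enumerate}
\end{examples}

For $C^*$-algebras, (1) is known to imply (2) \cite{Pfitzner1994, SaitoWright2003}. We do not use this. In particular, our proofs for von Neumann algebras do not rely on Pfitzner's theorem.

\section{A theorem on control functionals}
\label{sec:control}

We now show that a null sequence of seminorms is eventually small on all contractions that are small for one positive functional. Such control functionals are familiar from the descriptions of weak compactness by Akemann \cite{Akemann1967} and Jarchow \cite{Jarchow1986}, and the result is closely related to \cite{Pfitzner1994}, where failure of weak compactness is detected by orthogonal sequences. Theorem~\ref{thm:series} allows for a short direct proof, since we need not make anything orthogonal.

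For $\rho \in A'_+$ we set
\[
	S_\rho := \{x \in B_{A''} : \rho(x^*x) \le 1 \text{ and } \rho(xx^*) \le 1\}.
\]

\begin{theorem}
\label{thm:control}
Let $A$ satisfy {\upshape(G)} and let $(p_n)$ be a null sequence of seminorms on $A$, extended to $A''$ by~\eqref{eq:extension}.
\begin{enumerate}[label=\upshape(\alph*)]
	\item\label{thm:control:itm:uniform}
	For every $\varepsilon > 0$ there exist $\rho \in A'_+$ and $n_0 \in \bbN$ such that $p_n(x) \le \varepsilon$ for all $x \in S_\rho$ and all $n \ge n_0$.

	\item\label{thm:control:itm:pointwise}
	One has $p_n(x) \to 0$ for each $x \in A''$.
\end{enumerate}
\end{theorem}

\begin{proof}
After rescaling we have $p_n \le \norm{\argument}$ for all $n$. Let $\varepsilon > 0$ and $\delta := \varepsilon/4$. The first two steps prove the following claim:
\begin{itemize}
	\item[$(*)$] There exist $\rho_0 \in A'_+$ and $n_0 \in \bbN$ such that $p_n(x) \le \delta$ whenever $n \ge n_0$, $x \in B_A^+$ and $\rho_0(x) \le 1$.
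\end{itemize}

\emph{Step~1:} We assume that $(*)$ fails and choose nets that witness this.

Give $A'_+ \times \bbN$ the product order, which is directed. For each index $j = (\rho,m)$ there are $n_j \ge m$ and $x_j \in B_A^+$ such that $\rho(x_j) \le 1$ and $p_{n_j}(x_j) > \delta$. Then $n_j \to \infty$. Also, $x_j \to 0$ weakly: if $\omega \in A'_+$ and $R > 0$, then $0 \le \omega(x_j) \le 1/R$ for all $j \ge (R\omega, 1)$.

The Hahn--Banach theorem on $A_\sa$ gives hermitian functionals $\varphi_j \in B_{A'}$ such that $\modulus{\varphi_j(\argument)} \le p_{n_j}$ on $A_\sa$ and $\varphi_j(x_j) > \delta$. Let $\varphi_j = \varphi_j^+ - \varphi_j^-$ be the Jordan decomposition and put $\sigma_j := \varphi_j^+ + \varphi_j^-$. Then $\norm{\sigma_j} = \norm{\varphi_j} \le 1$. After passing to a subnet, $(\sigma_j)$ converges weak* to some $\sigma \in A'_+$.

For $h \in A_\sa$ and $x \in B_A$ the Cauchy--Schwarz inequality gives
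\begin{equation}
\label{eq:cs}
	\max\{\modulus{\varphi_j(hx)}, \modulus{\varphi_j(xh)}\}
	\le \sum_{\pm} \varphi_j^\pm(h^2)^{1/2}\, \varphi_j^\pm(1)^{1/2}
	\le \sigma_j(h^2)^{1/2}.
\end{equation}

\emph{Step~2:} We construct an order bounded series.

Put $\beta := \delta^2/16$. We recursively choose $z_k \in A_+$ and integers $m_k \ge k$ such that the sums $s_k := z_1 + \dots + z_k$ satisfy
\[
	s_k \le 1, \qquad \sigma(s_k) < \beta, \qquad \text{and} \qquad p_{m_k}(z_k) > \delta/2 .
\]
Let $s := s_{k-1}$ be given, where $s_0 := 0$, and set $c := (1-s)^{1/2}$. Since $\sigma_j(s) \to \sigma(s) < \beta$ and $\sigma(cx_jc) \to 0$, there is an index $j$ with
\[
	n_j \ge k, \qquad \sigma_j(s) < \beta, \qquad \sigma(s + c x_j c) < \beta.
\]
Define $z_k := c x_j c$ and $m_k := n_j$. Then $s_k \le s + c^2 = 1$ and $\sigma(s_k) < \beta$. Moreover,
\[
	x_j - z_k = (1-c)x_j + c x_j(1-c)
	\qquad \text{and} \qquad
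	(1-c)^2 \le 1 - c^2 = s.
\]
So~\eqref{eq:cs} yields $\modulus{\varphi_j(x_j - z_k)} \le 2 \beta^{1/2} = \delta/2$, and hence $p_{m_k}(z_k) \ge \varphi_j(z_k) > \delta/2$.

This completes the recursion. The sequence $(z_k)$ contradicts Theorem~\ref{thm:series} for $X = A_\sa$. Thus $(*)$ holds.
\smallskip

\emph{Step~3:} We prove~\ref{thm:control:itm:uniform}.

Set $\rho := 2\norm{\rho_0}\rho_0$ and let $n \ge n_0$. First consider $x \in B_A$ with $\rho(x^*x) \le 2$ and $\rho(xx^*) \le 2$. Let $h$ be the positive or the negative part of $\re x$ or of $\im x$. Then $h \in B_A^+$ and
\[
	h^2 \le (\re x)^2 + (\im x)^2 = \tfrac12 (x^*x + xx^*).
\]
Hence $\rho_0(h)^2 \le \norm{\rho_0}\rho_0(h^2) = \frac12\rho(h^2) \le 1$. Applying $(*)$ to these four elements gives $p_n(x) \le \varepsilon$.

Now let $x \in S_\rho$. Choose a net $(a_j)$ in $B_A$ that converges $\sigma$-strong* to $x$. Eventually $\rho(a_j^*a_j) \le 2$ and $\rho(a_ja_j^*) \le 2$. So $p_n(x) \le \varepsilon$ by weak* lower semicontinuity.
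\smallskip

\emph{Step~4:} We prove~\ref{thm:control:itm:pointwise}.

Let $x \in B_{A''}$. By Kaplansky's theorem there is $a \in B_A$ with $\frac12(x-a) \in S_\rho$. Hence $p_n(x) \le p_n(a) + 2\varepsilon$ for $n \ge n_0$. As $p_n(a) \to 0$ and $\varepsilon$ was arbitrary, the claim follows.
\end{proof}

\section{Norm convergence of operator sequences}
\label{sec:sequences}

This is our main result.

\begin{theorem}
\label{thm:sequences}
Let $A$ be a von Neumann algebra or, more generally, a $C^*$-algebra that satisfies {\upshape(G)}. Let $(T_n)$ be a sequence in $\calL(A)$ that converges strongly to $\id$, and assume that $c := \limsup_{n} \norm{T_n} \le 2$. Then
\begin{equation}
\label{eq:main}
	\limsup_{n \to \infty} \norm{T_n - \id} \le 4 - \frac{4}{c^2}.
\end{equation}
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}[label=(\alph*)]
	\item One always has $c \ge 1$. The right hand side of~\eqref{eq:main} equals $0$ for $c = 1$ and $1$ for $c = 2/\sqrt3$. For $c = 2$ it meets the trivial bound $1+c$.

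	\item The operators $T_n$ need not be weak* continuous, and they need not preserve adjoints.

	\item On $\calL(\ell^2)$, equality occurs for each $c \in [1,2]$; see Example~\ref{exa:schur}.
\end{enumerate}
\end{remarks}

For the proof we start with a contraction $y$ that is moved far by $T_n$. We then alter a multiple of $y$, by an element that is almost fixed by $T_n$, into a contraction whose norm is increased by $T_n$. The next proposition makes this possible. For $t \in [0,1]$ and $d \ge 0$ we put
\begin{equation}
\label{eq:gamma}
	\gamma(t,d) := 1 + 2t^2 d - t^4 d(4-d).
\end{equation}

\begin{proposition}
\label{prop:completion}
Let $A$ satisfy {\upshape(G)}, let $(p_n)$ be a null sequence of seminorms on $A$ and let $\varepsilon > 0$. Then there is $n_1 \in \bbN$ with the following property: for all $n \ge n_1$, $y \in B_A$, $w \in A$ and $t \in [0,1]$ there exists $z \in B_A$ such that
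\begin{equation}
\label{eq:completion}
	p_n(z - ty) < \varepsilon
	\qquad \text{and} \qquad
	\norm{z + tw}^2 > \gamma(t,\norm{w}) - \varepsilon.
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta := \varepsilon/5$. By Theorem~\ref{thm:control}\ref{thm:control:itm:uniform} there are $\rho \in A'_+$ and $n_0$ such that $p_n \le \delta$ on $S_\rho$ for all $n \ge n_0$. By Theorem~\ref{thm:control}\ref{thm:control:itm:pointwise}, $p_n \to 0$ uniformly on bounded subsets of each finite-dimensional subspace of $A''$. We identify $e_iA''$ with $\calL(H_i)$ as described in the introduction.
\smallskip

\emph{Step~1:} We find a number $n_1$ and, for each $i \in I$, a projection $Q_i \in \calL(H_i)$ that is equal to $e_i$ or has rank $2$, such that
\begin{equation}
\label{eq:rows}
	p_n(b) \le 2\delta \norm{b}
\end{equation}
for all $n \ge n_1$ and all $b \in \calL(H_i)$ with $(e_i - Q_i)b(e_i - Q_i) = 0$.

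It suffices to consider contractions $b$. If $\rho(e_i) \le 1$, we take $Q_i := e_i$. Every contraction in $\calL(H_i)$ then lies in $S_\rho$, so~\eqref{eq:rows} holds for $n \ge n_0$.

Since $\sum_i \rho(e_i) \le \norm{\rho}$, only finitely many indices $i$ remain. So it is enough to obtain~\eqref{eq:rows} for all large $n$ for each of them separately. If $H_i$ is finite-dimensional, the choice $Q_i := e_i$ works by uniform convergence.

Let $H_i$ be infinite-dimensional. As $\rho$ is normal on $A''$, there is a finite rank projection $P \in \calL(H_i)$ with $\rho(e_i - P) \le 1$. Choose a projection $Q_i \le e_i - P$ of rank $2$. Let $b$ be a contraction with $(e_i - Q_i)b(e_i - Q_i) = 0$. From $P \le e_i - Q_i$ we get $Pb = PbQ_i$ and $bP = Q_ibP$. Therefore,
\[
	b = (e_i - P)b(e_i - P) + \big(PbQ_i + Q_ibP\big).
\]
The first summand lies in $S_\rho$. The second one has norm at most $2$ and lies in a finite-dimensional space that does not depend on $b$. This gives~\eqref{eq:rows} for all large $n$.
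\smallskip

\emph{Step~2:} We solve~\eqref{eq:completion} in $B_{A''}$.

Fix $n \ge n_1$ and $y,w,t$ as in the statement. Since $\gamma$ is continuous, there are $i \in I$ and a unit vector $\xi \in H_i$ with $\gamma(t,\norm{\pi_i(w)\xi}) > \gamma(t,\norm{w}) - \varepsilon$. Lemma~\ref{lem:hilbert} in the appendix provides a contraction $\tilde z \in \calL(H_i)$ such that
\[
	(e_i - Q_i)(\tilde z - t e_i y)(e_i - Q_i) = 0
	\quad \text{and} \quad
	\norm{\tilde z + t e_i w}^2 > \gamma(t,\norm{w}) - \varepsilon.
\]
As $e_i$ is central, $z_0 := \tilde z + t(1-e_i)y$ is a contraction in $A''$ and $\norm{z_0 + tw} \ge \norm{\tilde z + te_iw}$. The element $z_0 - ty = \tilde z - te_iy$ has norm at most $2$, so~\eqref{eq:rows} gives $p_n(z_0 - ty) \le 4\delta < \varepsilon$. Thus $z_0$ satisfies~\eqref{eq:completion}.
\smallskip

\emph{Step~3:} We return to $A$.

If $\gamma(t,\norm{w}) < \varepsilon$, then $z := ty$ satisfies~\eqref{eq:completion}. Otherwise put $r := (\gamma(t,\norm{w}) - \varepsilon)^{1/2}$ and choose $\psi \in B_{A'}$ with $\re \psi(z_0 + tw) > r$. By Goldstine's theorem, $z_0$ is in the weak* closure of the convex set
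\[
	K := \{z \in B_A : \re \psi(z + tw) > r\}.
\]
Each $z \in K$ satisfies the second inequality in~\eqref{eq:completion}. Suppose that none satisfies the first. Then $K - ty$ is disjoint from the open absolutely convex set $U := \{x \in A : p_n(x) < \varepsilon\}$. By the separation theorem there is $\varphi \in A'$ with $\re\varphi < \varepsilon$ on $U$ and $\re\varphi \ge \varepsilon$ on $K - ty$. The former implies $\modulus{\varphi(\argument)} \le p_n$ on $A$, and the latter implies $\re\varphi(z_0 - ty) \ge \varepsilon$. So $p_n(z_0 - ty) \ge \varepsilon$, contrary to Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequences}]
Put $d := \limsup_n \norm{T_n - \id}$, so that $d \le 1 + c \le 3$. After passing to a subsequence, there are $y_n \in B_A$ such that the vectors $w_n := T_ny_n - y_n$ satisfy $\norm{w_n} \to d$. We still have $\limsup_n\norm{T_n} \le c$.

Let $\varepsilon > 0$ and $t := (4-d)^{-1/2} \in [0,1]$. Apply Proposition~\ref{prop:completion} to the seminorms $p_n(x) := \norm{T_nx - x}$. For all large $n$ we obtain $z_n \in B_A$ with $p_n(z_n - ty_n) < \varepsilon$ and $\norm{z_n + tw_n}^2 > \gamma(t,\norm{w_n}) - \varepsilon$. The identity
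\[
	z_n + tw_n = T_nz_n - (T_n - \id)(z_n - ty_n)
\]
shows that $\norm{z_n + tw_n} \le \norm{T_n} + \varepsilon$. We let $n \to \infty$ and then $\varepsilon \downarrow 0$, and find
\[
	c^2 \ge \gamma(t,d) = 1 + \frac{2d}{4-d} - \frac{d}{4-d} = \frac{4}{4-d}.
\]
This is~\eqref{eq:main}.
\end{proof}

\begin{corollary}
\label{cor:positive}
Let $A$ satisfy {\upshape(G)}. If a sequence of positive operators, or of contractions, on $A$ converges strongly to $\id$, then it converges in operator norm.
\end{corollary}

\begin{proof}
For positive operators one has $\norm{T_n} = \norm{T_n 1} \to 1$. So Theorem~\ref{thm:sequences} applies with $c = 1$ in both cases.
\end{proof}

To see that~\eqref{eq:main} is optimal, we use the standard factorization of Schur multipliers, see e.g.\ \cite[Chapter~8]{Paulsen2002}.

\begin{example}
\label{exa:schur}
Let $A = \calL(\ell^2)$, let $(u_k)_{k \ge 0}$ be an orthonormal basis of $\ell^2$ and write $x_{jk} := \inner{u_j}{xu_k}$ for $x \in A$. For $n \ge 1$ define a projection $E_n \in \calL(A)$ of norm $1$ by $E_nx := x_{0n}\,\theta_{u_0,u_n}$. Let $d \in (0,3]$ and let $(d_n)_{n \ge 1}$ be a sequence in $[0,d]$. Since $\sum_n \modulus{x_{0n}}^2 \le \norm{x}^2$, the series $\sum_n d_nE_n$ converges strongly. We claim that
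\begin{equation}
\label{eq:schur}
	\Big\lVert \id - \sum_{n \ge 1} d_nE_n \Big\rVert \le \frac{2}{\sqrt{4-d}}.
\end{equation}
In particular, the operators $T_n := \id - dE_n$ converge strongly to $\id$ and satisfy $\norm{T_n - \id} = d$ and $\norm{T_n} \le 2/\sqrt{4-d}$. By Theorem~\ref{thm:sequences} this forces $c = 2/\sqrt{4-d}$ and equality in~\eqref{eq:main}. Every $c \in (1,2]$ arises in this way.
\end{example}

\begin{proof}
Put $d_0 := 0$ and $\kappa := 1 - d/2$. Define vectors in $\bbC^2$ by
\[
	a_0 := \big(\kappa, \sqrt{1-\kappa^2}\big), \quad
	a_j := (1,0) \ \ (j \ge 1), \quad
	b_k := \Big(1, \frac{d/2 - d_k}{\sqrt{1-\kappa^2}}\Big) \ \ (k \ge 0).
\]
Then $\inner{a_0}{b_k} = 1 - d_k$ and $\inner{a_j}{b_k} = 1$ for $j \ge 1$. All $a_j$ have norm $1$, and
\[
	\norm{b_k}^2 \le 1 + \frac{d^2/4}{d - d^2/4} = \frac{4}{4-d}.
\]
Define $V,W : \ell^2 \to \ell^2 \otimes \bbC^2$ by $Vu_j := u_j \otimes a_j$ and $Wu_k := u_k \otimes b_k$. A comparison of matrix entries shows that the operator in~\eqref{eq:schur} is $x \mapsto V^*(x \otimes 1)W$. Its norm is at most $\norm{V}\norm{W} \le 2/\sqrt{4-d}$.
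\end{proof}

\section{Semigroups and dissipative operators}
\label{sec:semigroups}

We can now complete the solution of the problem from the introduction.

\begin{corollary}
\label{cor:semigroups}
Let $A$ be a von Neumann algebra or, more generally, a $C^*$-algebra that satisfies {\upshape(G)}. If a $C_0$-semigroup $(T(t))_{t \ge 0}$ on $A$ satisfies
\[
	\limsup_{t \downarrow 0} \norm{T(t)} < \frac{2}{\sqrt3},
\]
then its generator is bounded. In particular, every positive $C_0$-semigroup and every contractive $C_0$-semigroup on $A$ has a bounded generator.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:sequences}, applied to $T(t_n)$ for sequences $t_n \downarrow 0$, shows that $\limsup_{t \downarrow 0}\norm{T(t) - \id} < 1$. So for small $h > 0$ the operator $x \mapsto \frac1h\int_0^h T(t)x \dx t$ has distance less than $1$ from $\id$ and is thus surjective. Its range lies in the domain of the generator, which is therefore bounded by the closed graph theorem. If the semigroup is positive, then $\norm{T(t)} = \norm{T(t)1} \to 1$ as $t \downarrow 0$.
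\end{proof}

\begin{examples}
\label{exas:semigroups}
\leavevmode
\begin{enumerate}[label=(\alph*)]
	\item\label{exas:semigroups:itm:sharp}
	The constant is optimal. With the notation of Example~\ref{exa:schur}, set
	\[
		T(t) := \id - \sum_{n \ge 1} (1 - e^{-nt})E_n \qquad (t \ge 0).
	\]
	This operator multiplies the entries $x_{0n}$ by $e^{-nt}$ and leaves all other entries unchanged, so we obtain a semigroup on $\calL(\ell^2)$. It is strongly continuous because $\norm{T(t)x - x}^2 = \sum_n (1-e^{-nt})^2\modulus{x_{0n}}^2$. Its generator has the eigenvalues $-n$ and is thus unbounded. Yet $\norm{T(t)} \le 2/\sqrt3$ for all $t \ge 0$, by~\eqref{eq:schur} with $d = 1$.

	\item Condition (G) cannot be omitted. Indeed, the rotation group on the continuous functions on the unit circle is positive and has an unbounded generator.

	\item\label{exas:semigroups:itm:spin}
	The order theoretic assumptions of Theorem~\ref{thm:series} do not suffice without the algebra structure. Order $X := \bbR \oplus \ell^2$ by the cone $\{(s,\xi) : \norm{\xi} \le s\}$. This cone is normal and has non-empty interior. The space is reflexive, and every order bounded increasing sequence converges since its first coordinates do. So $X$ satisfies both (1) and (2) in Theorem~\ref{thm:series}. But each contractive $C_0$-semigroup $(S(t))_{t \ge 0}$ on $\ell^2$ gives a positive $C_0$-semigroup $(1 \oplus S(t))_{t \ge 0}$ on $X$.
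\end{enumerate}
\end{examples}

Recall that a linear operator $D$ is \emph{dissipative} if $\norm{u} \le \norm{u - sDu}$ for all $u \in \dom D$ and all $s > 0$. Such an operator is not assumed to have an extension that generates a semigroup, so Corollary~\ref{cor:semigroups} says nothing about it. Proposition~\ref{prop:completion} still applies, with a different choice of seminorms.

\begin{theorem}
\label{thm:dissipative}
Let $A$ satisfy {\upshape(G)} and let $D : A \supseteq \dom D \to A$ be a densely defined linear operator. Assume that there are a number $c \in [1, 2/\sqrt3)$ and non-zero scalars $s_n \to 0$ such that
\[
	\norm{u} \le c \norm{u - s_nDu} \qquad \text{for all } u \in \dom D \text{ and all } n.
\]
Then $D$ is bounded. In particular, every densely defined dissipative operator on $A$ is bounded.
\end{theorem}

\begin{proof}
Consider the seminorms
\[
	p_n(x) := \inf\{\norm{x - v} + \modulus{s_n}\norm{Dv} : v \in \dom D\} \le \norm{x}.
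\]
They form a null sequence since $\dom D$ is dense. Let $\varepsilon \in (0,1)$, let $n := n_1$ be the number from Proposition~\ref{prop:completion}, and write $s := s_n$.

Suppose that $D$ is unbounded. Then so is $\id - sD$. Hence there is $u \in \dom D$ such that $\norm{u} < \varepsilon$ and $y := u - sDu$ has norm $1$. We apply the proposition with $w := -y$ and $t := 1/\sqrt3$, for which $\gamma(t,1) = 4/3$. This yields $z \in B_A$ and $v \in \dom D$ such that
\[
	\norm{z - ty - v} + \modulus{s}\norm{Dv} < \varepsilon
	\qquad \text{and} \qquad
	\norm{z - ty}^2 > \tfrac43 - \varepsilon .
\]
The vector $v + tu \in \dom D$ thus has norm at least $(\frac43 - \varepsilon)^{1/2} - 2\varepsilon$. On the other hand,
\[
	(\id - sD)(v + tu) = z - (z - ty - v) - sDv
\]
has norm at most $1 + \varepsilon$. So $(\frac43 - \varepsilon)^{1/2} - 2\varepsilon \le c(1+\varepsilon)$. For small $\varepsilon$ this contradicts $c < 2/\sqrt3$.
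\end{proof}

The constant is optimal here, too. By the Laplace transform formula for the resolvent, the generator in Example~\ref{exas:semigroups}\ref{exas:semigroups:itm:sharp} satisfies $\norm{u} \le \frac{2}{\sqrt3}\norm{u - sDu}$ for all $s > 0$.

The space in Example~\ref{exas:semigroups}\ref{exas:semigroups:itm:spin} is a spin factor and hence a JBW-algebra. We do not know whether this is the only obstruction among such Jordan algebras.

\begin{open_problem}
Let $X$ be a JBW-algebra that has no infinite-dimensional spin factor as a direct summand. Does every positive $C_0$-semigroup on $X$ have a bounded generator?
\end{open_problem}

\section{Dense subalgebras and derivations}
\label{sec:subalgebras}

The domain of the generator in Example~\ref{exas:semigroups}\ref{exas:semigroups:itm:sharp} is a Banach space that embeds continuously, densely and properly into $\calL(\ell^2)$. We now show that no Banach algebra can do so. For the commutative predecessor of this result we refer to Bade and Curtis \cite{BadeCurtis1966}.

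\begin{theorem}
\label{thm:subalgebras}
Let $A$ satisfy {\upshape(G)}. Let $C_1 \subseteq C_2 \subseteq \dots$ be non-empty absolutely convex subsets of $A$ with dense union. Assume that for each $m$ there is an $l$ such that $x + y \in C_l$ and $xy \in C_l$ for all $x,y \in C_m$. Then $B_A \subseteq \overline{C_m}$ for some $m$.
\end{theorem}

\begin{proof}
Write $B := B_A$. The sets $C_m \cap mB$ satisfy the same assumptions, so we may assume that each $C_m$ is bounded. Note that every scalar multiple of a set $C_m$ is contained in some $C_l$.
\smallskip

\emph{Step~1:} We measure the distance from the sets $C_m$.

For bounded $S \subseteq A$ let
\[
	\alpha(S) := \inf\{r > 0 : S \subseteq C_m + rB \text{ for some } m\}.
\]
The function $\alpha$ is monotone, homogeneous and subadditive with respect to sums of sets. It satisfies $\alpha(B) \le 1$ and, by density, vanishes on finite sets. We also have $\alpha(aC_mb) = 0$ for all $a,b \in A$. Indeed, this is clear for $a,b \in \bigcup_l C_l$, and the general case follows by approximation since $C_m$ is bounded.

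Put $N(a,b) := \alpha(aBb)$ for $a,b \in A$. Then $N$ is a seminorm in each variable and $N(a,b) \le \norm{a}\norm{b}$. If $S \subseteq C_m + rB$, then $aSb \subseteq aC_mb + r\,aBb$. Hence $\alpha(aSb) \le N(a,b)\alpha(S)$, and in particular
\begin{equation}
\label{eq:submult}
	N(a\tilde a, \tilde b b) \le N(a,b)\, N(\tilde a,\tilde b) \qquad (a,\tilde a,b,\tilde b \in A).
\end{equation}
It follows that, if one variable of $N$ is fixed, then the kernel in the other variable is a closed two-sided ideal.

It suffices to prove that $N(1,1) \le 1/2$. Indeed, we then have $B \subseteq C_m + \frac34 B$ for some $m$. Iteration gives $B \subseteq 4C_m + (\frac34)^k B$ for all $k$, and so $B \subseteq \overline{4C_m}$.
\smallskip

\emph{Step~2:} We construct an ideal $J$ such that $N = 0$ on $J \times J$.

The formula
\[
	p_m(x) := \inf\{\norm{x - v} + \lambda/m : \lambda \ge 0, \ v \in \lambda C_m\}
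\]
defines a null sequence of seminorms, and $p_m(x) < 1/4$ implies $x \in mC_m + \frac14B$. So Theorem~\ref{thm:control} gives $\rho \in A'_+$ such that $\alpha(S_\rho \cap A) \le 1/4$.

Let $P := \{a \in B_A^+ : \rho(a) \le 1\}$. For $a,\tilde a \in P$ one has $aB\tilde a \subseteq S_\rho$ and thus $N(a,\tilde a) \le 1/4$. Call $h \in A$ \emph{small} if $ah = ha = h$ for some $a \in P$. If $h$ and $\tilde h$ are small, with corresponding elements $a, \tilde a \in P$, then~\eqref{eq:submult} gives
\[
	N(h,\tilde h) = N(ah, \tilde h\tilde a) \le \tfrac14 N(h,\tilde h),
\]
so $N(h,\tilde h) = 0$. Let $J$ be the closed two-sided ideal generated by the small elements. By Step~1, $N$ vanishes on $J \times J$.
\smallskip

\emph{Step~3:} We show that $A/J$ is finite-dimensional.

Otherwise there is $x \in A_\sa$ such that $x + J$ has infinite spectrum, since every infinite-dimensional $C^*$-algebra contains a self-adjoint element with infinite spectrum. Choose an integer $k > \norm{\rho}$ and distinct points $\lambda_1,\dots,\lambda_k$ in this spectrum. Choose continuous functions $f_j,g_j : \bbR \to [0,1]$ such that $f_j(\lambda_j) = 1$, $f_jg_j = f_j$, and the $g_j$ have disjoint supports. Since $\sum_j \rho(g_j(x)) \le \norm{\rho} < k$, one of the elements $g_j(x)$ is in $P$. For this $j$ the element $f_j(x)$ is small. But $f_j(x + J) \ne 0$, which is a contradiction.

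Consequently, for each $\delta > 0$ there is a finite set $F \subseteq B$ such that every element of $B$ has distance less than $\delta$ from $F + J$. Then $B \subseteq F + (2+\delta)(B \cap J) + \delta B$. Letting $\delta \downarrow 0$ we obtain
\begin{equation}
\label{eq:ideal}
	N(a,b) \le 2\,\alpha\big(a(B \cap J)b\big) \qquad (a,b \in A).
\end{equation}

\emph{Step~4:} We show that $N(1,1) \le 1/2$.

An increasing approximate unit of $J$ converges weak* to a central projection $e \in A''$ that acts as a unit on $J$. So there is $u \in J \cap B_A^+$ with $\rho(e - u) \le 1$. Put $b := 1 - u$. For $x \in B \cap J$, both $bx^*xb$ and $bxx^*b$ are dominated by $beb = (e-u)^2 \le e - u$. Hence, for $a \in P$, the three sets
\[
	a(B \cap J)b, \qquad b(B \cap J)a, \qquad b(B \cap J)b
\]
are contained in $S_\rho$. By~\eqref{eq:ideal}, each of the numbers $N(a,b)$, $N(b,a)$ and $N(b,b)$ is at most $1/2$.

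Let $h$ be small, with corresponding element $a \in P$. Since $N(h,u) = 0$, we get
\[
	N(h,1) \le N(h,b) = N(ah, b) \le N(a,b)N(h,1) \le \tfrac12 N(h,1).
\]
So $N(h,1) = 0$, and in the same way $N(1,h) = 0$. By Step~1 this extends from small elements to all of $J$. In particular, $N(u,1) = 0$ and $N(b,u) \le N(b,1)N(1,u) = 0$. Finally,
\[
	N(1,1) \le N(u,1) + N(b,u) + N(b,b) \le \tfrac12 . \qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:subalgebras}
Let $A$ be a von Neumann algebra or, more generally, a $C^*$-algebra that satisfies {\upshape(G)}.
\begin{enumerate}[label=\upshape(\alph*)]
	\item Every continuous homomorphism with dense range from a Banach algebra into $A$ is surjective.

	\item Every closable derivation from a dense subalgebra of $A$ into a Banach $A$-bimodule is bounded.

	\item If an increasing sequence of closed subalgebras has dense union in $A$, then one of them is equal to $A$.
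\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $\Phi : E \to A$ be such a homomorphism. Theorem~\ref{thm:subalgebras}, applied to $C_m := \Phi(mB_E)$, shows that the closure of $\Phi(B_E)$ is a neighbourhood of $0$. As $E$ is complete, the usual iteration from the proof of the open mapping theorem shows that $\Phi$ is surjective.

(b) The closure of the derivation is again a derivation. Its domain is a Banach algebra for a suitable multiple of the graph norm, so it equals $A$ by (a). The closed graph theorem gives the claim.

(c) Apply Theorem~\ref{thm:subalgebras} to the given subalgebras.
\end{proof}

\appendix

\section{Completing a contraction by a row and a column}
\label{app:completion}

This appendix contains the Hilbert space lemma needed for Proposition~\ref{prop:completion}. The use of a defect operator to complete a contraction is classical, see for instance \cite{Parrott1978}. The point here is to choose the completion such that a given perturbation increases its norm. The function $\gamma$ was defined in~\eqref{eq:gamma}.

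\begin{lemma}
\label{lem:hilbert}
Let $H$ be a Hilbert space and let $Q \in \calL(H)$ be an orthogonal projection that is equal to $1$ or has rank at least $2$. Let $y,w \in \calL(H)$ with $\norm{y} \le 1$, let $t \in [0,1]$ and let $\xi \in H$ be a unit vector. Then there is a contraction $z \in \calL(H)$ such that
\[
	(1-Q)(z - ty)(1-Q) = 0
	\qquad \text{and} \qquad
	\norm{z + tw}^2 \ge \gamma(t,\norm{w\xi}).
\]
\end{lemma}

\begin{proof}
Write $w\xi = d\eta$ with $d \ge 0$ and a unit vector $\eta$. If $Q = 1$, take $z := \theta_{\eta,\xi}$. Then $\norm{z + tw}^2 \ge (1+td)^2 \ge (1+t^2d)^2 \ge \gamma(t,d)$. From now on, let $Q$ have rank at least $2$.
\smallskip

\emph{Step~1:} We choose auxiliary vectors.

Put $s := (1-t^2)^{1/2}$ and $x := t(1-Q)y(1-Q)$, so that $\norm{x} \le t$. Choose a unit vector $f \in QH$ that is orthogonal to $\eta$. It is also orthogonal to the range of $x$. The vector $v_0 := t\,x\xi + s^2\eta$ has norm at most $t^2 + s^2 = 1$ and is orthogonal to $f$. With $r := (1 - \norm{v_0}^2)^{1/2}$, the vector $v := v_0 + rf$ therefore satisfies
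\begin{equation}
\label{eq:v}
	\norm{v} = 1
	\qquad \text{and} \qquad
	\re\inner{\eta}{v} \ge s^2 - t^2 = 1 - 2t^2.
\end{equation}
Next, choose a unit vector $g \in QH$ that is orthogonal to $\xi$. By changing its sign if necessary, we achieve
\begin{equation}
\label{eq:sign}
	\re\inner{v + t^2d\eta}{wg} \ge 0.
\end{equation}
Note that $xg = 0$ and that $\zeta := t\xi + sg$ is a unit vector.
\smallskip

\emph{Step~2:} We add a column and a row to $x$.

Let $R := x + s\,\theta_{\eta,g}$. Since $xg = 0$, we have $RR^* = xx^* + s^2\theta_{\eta,\eta} \le t^2 + s^2 = 1$. So $R$ is a contraction. Its range is orthogonal to $f$, and $R\zeta = v_0$.

The defect operator $\Delta := (1 - R^*R)^{1/2}$ satisfies $\norm{\Delta\zeta} = r$. Hence there is a contraction $V \in \calL(H)$ with range in $\bbC f$ such that $V\Delta\zeta = rf$. Define $z := R + V\Delta$. For $h \in H$ one has
\[
	\norm{zh}^2 = \norm{Rh}^2 + \norm{V\Delta h}^2 \le \norm{Rh}^2 + \norm{\Delta h}^2 = \norm{h}^2 .
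\]
So $z$ is a contraction, and $z\zeta = v$. Since $f,g \in QH$, we have $(1-Q)z(1-Q) = x$. This is the first assertion.
\smallskip

\emph{Step~3:} We estimate the norm.

One has $(z + tw)\zeta = v + t^2d\eta + ts\,wg$. By~\eqref{eq:sign} and~\eqref{eq:v},
\[
	\norm{z + tw}^2
	\ge \norm{v + t^2d\eta}^2
	\ge 1 + 2t^2d(1 - 2t^2) + t^4d^2
	= \gamma(t,d). \qedhere
\]
\end{proof}

\end{document}
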